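\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\vol{\operatorname{vol}}
\def\sys{\operatorname{sys}}
\def\rot{\operatorname{rot}}
\def\CZ{\operatorname{CZ}}
\def\Sp{\operatorname{Sp}}
\def\SLt{\widetilde{\operatorname{SL}}_2}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\mA{\mathsf{A}}
\def\mB{\mathsf{B}}
\def\mC{\mathsf{C}}

\begin{document}

\title{On the volume of dynamically convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

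\begin{abstract}
We prove that for every $n\ge 6$ there are dynamically convex domains in $\RR^{2n}$ with systole $1$ and arbitrarily small volume. Thus Viterbo's inequality, which holds for convex domains up to a constant, fails for dynamically convex domains whatever the constant. This answers, in these dimensions, a question raised for $S^3$ by Abbondandolo, Bramham, Hryniewicz and Salom\~ao. It follows that normalized symplectic capacities are not comparable on dynamically convex domains. We also obtain a quasi-flat of such domains, for the symplectic Banach-Mazur distance, one half of which consists of ellipsoids while the other half diverges linearly from all convex domains. The construction applies to any nondegenerate, strongly index-positive Reeb flow in dimension at least $11$.
\end{abstract}


\maketitle

\section{Introduction}

\subsection{Domains in $\RR^{2n}$}

Let $X\subset\RR^{2n}$ be a star-shaped domain, that is, a compact domain whose boundary is smooth and transverse to the radial vector field. The form $\lambda_0=\frac12\sum(x_idy_i-y_idx_i)$ restricts to a contact form on $\partial X$. The {\em systole} $\sys(X)$ is the least period of a closed Reeb orbit, and the {\em systolic ratio} is
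\[ \frac{\sys(X)^n}{n!\,\vol(X)} .\]
Following Hofer, Wysocki and Zehnder \cite{hwz}, one calls $X$ {\em dynamically convex} if every closed Reeb orbit has Conley-Zehnder index at least $n+1$. This condition is the usual symplectically invariant substitute for convexity.

The basic quantitative fact about convex domains is that their volume controls their symplectic size. Viterbo \cite{vit} proved that
\begin{equation}\label{eqn:viterbo}
c(X)^n\le C_n\cdot n!\,\vol(X)
\end{equation}
for every convex $X$, where $c$ is the systole or any normalized capacity. Artstein-Avidan, Milman and Ostrover \cite{amo} showed that $C_n^{1/n}$ can be bounded independently of $n$, and Haim-Kislev and Ostrover \cite{hko} disproved Viterbo's conjecture that $C_n=1$. One would like to know whether \eqref{eqn:viterbo} has a dynamical explanation.

\begin{question}\label{que:main}
For fixed $n$, is the systolic ratio of dynamically convex domains in $\RR^{2n}$ bounded?
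\end{question}

This was raised for $n=2$ by Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{abhs2}, who found dynamically convex examples with ratio close to $2$. Without an index condition the ratio is unbounded, by \cite{abhs1} for $n=2$ and by Sa\u glam \cite{saglam} in general. Those constructions remove volume by making the flow twist negatively, and this creates orbits of negative index. It is asked in \cite[\S 1.2]{abhs2} whether a large systolic ratio forces such orbits.

Dynamical convexity is known to be weaker than convexity, by the work of Chaidez and Edtmair \cite{ched,ched2}. In $\RR^4$ the difference is visible at large scale, by Dardennes, Gutt, Ramos and Zhang \cite{dgrz} and by Cristofaro-Gardiner and Hind \cite{cgh}. These results leave Question~\ref{que:main} open. Indeed, the examples in \cite{dgrz,cgh} are monotone toric domains, on which all normalized capacities agree \cite{ghr,cgh2}. Melo, Ramos and Vicente \cite{mrv} recently proved the same agreement for dynamically convex domains in $\RR^4$ that are invariant under the Hopf action.

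We show that the answer is negative in all but finitely many dimensions.

\begin{theorem}\label{thm:main}
Let $n\ge6$. For every $\eps>0$ there is a dynamically convex domain $X\subset\RR^{2n}$ with $\sys(X)=1$ and $\vol(X)<\eps$.
\end{theorem}

Our domains have nondegenerate Reeb flows. Up to any given period and index, their closed orbits can be taken to be those of a given {\em irrational} ellipsoid, meaning an ellipsoid $E(a_1,\dots,a_n)$ with $a_i/a_j$ irrational for $i\ne j$. Write $c_1,c_2,\dots$ for the Gutt-Hutchings capacities \cite{gh}.

\begin{corollary}\label{cor:cap}
Let $n\ge 6$ and let $E\subset\RR^{2n}$ be an irrational ellipsoid. For all $N$ and $\eps>0$ there is a dynamically convex domain $X$ with $\vol(X)<\eps$ and $c_k(X)=c_k(E)$ for $k\le N$. In particular, the ratio of the cylindrical capacity to the Gromov width is unbounded on dynamically convex domains in $\RR^{2n}$.
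\end{corollary}

\begin{remark}
We do not settle Question~\ref{que:main} for $2\le n\le5$, and in particular the original case of $S^3$ remains open. Our key step is false in that case; see Remark~\ref{rem:plane}.
\end{remark}

\subsection{The symplectic Banach-Mazur distance}

The coarse symplectic Banach-Mazur distance $d_{SM}(U,V)$, due to Ostrover and Polterovich, is the infimum of $\ln T$ over those $T$ for which $U$ embeds symplectically in $T\cdot V$ and $V$ in $T\cdot U$. Here $T\cdot U$ is the dilation of $U$ that multiplies areas by $T$. Cristofaro-Gardiner and Hind \cite{cgh} move away from the convex domains in $\RR^4$ by adding volume that the first capacities do not detect. Our construction moves the opposite way, by removing volume.

\begin{theorem}\label{thm:flat}
Let $n\ge6$. There is a quasi-isometric embedding $\Phi$ of $\RR^2$ into the space of dynamically convex domains in $\RR^{2n}$, with the pseudo-metric $d_{SM}$, such that $\Phi(x,y)$ is an ellipsoid for $y\le 0$ and
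\[ d_{SM}(\Phi(x,y),U)\ge cy-C \]
for every bounded domain $U$ that is convex or monotone toric. Here $c,C>0$ depend only on $n$.
\end{theorem}

\subsection{Closed contact manifolds}

Nothing in our argument is special to the sphere. Let $(Y,\xi)$ be a closed cooriented contact manifold of dimension $2m+1$ with $c_1(\xi)=0$, and fix a trivialization of the determinant line of $\xi$. Given a contact form $\alpha$, every closed Reeb orbit then has an index. More generally, every orbit segment has a rotation number, which for a closed orbit is half the index up to a bounded error; see \S\ref{sec:rot}.

We call $\alpha$ {\em strongly index-positive} if there are $c,C>0$ such that all segments of length $t$ have rotation number at least $ct-C$. We say that two nondegenerate contact forms for $\xi$ {\em agree up to level $T$} if they have the same closed orbits with $\min(\text{period},\text{index})\le T$, and the forms coincide near these orbits. We write $\vol(\alpha)=\int_Y\alpha\wedge(d\alpha)^m$.

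\begin{theorem}\label{thm:contact}
Suppose that $\dim Y\ge11$ and that $\alpha$ is nondegenerate and strongly index-positive. For all $T,\eps>0$ there is a nondegenerate, strongly index-positive contact form for $\xi$ that has volume less than $\eps$ and agrees with $\alpha$ up to level $T$.
\end{theorem}

\section{Proofs}

We write $\omega_0=d\lambda_0$ and $B^{2d}(b)=\{z\in\CC^d:\pi|z|^2\le b\}$. Hamiltonian vector fields are defined by $\iota_{X_H}\omega=dH$, so the flow of $-\pi|z|^2$ on $\CC$ makes one positive turn in unit time. The flow of $H$ is denoted by $\phi_H^t$.

\subsection{Rotation numbers}\label{sec:rot}

We first collect the standard facts that we use to estimate indices.

For $A\in\Sp(2m)$, let $e^{2\pi i\vartheta(A)}$ be the complex determinant of the unitary factor in the polar decomposition of $A$. Let $\Delta$ denote the net change of $\vartheta$ along a path. It is additive under direct sums, and it defines a function on the universal cover of $\Sp(2m)$ with $\Delta(a^{-1})=-\Delta(a)$. This function is a quasimorphism \cite{bg}. Twice its homogenization is the mean index of \cite{sz}, which is within $m$ of the Conley-Zehnder index and vanishes on paths of unipotent matrices. So there is a constant $D$, which we choose to work in all dimensions up to $2m$, such that
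\begin{equation}\label{eqn:qm}
|\Delta(ab)-\Delta(a)-\Delta(b)|\le D,\qquad |\CZ(a)-2\Delta(a)|\le D,
\end{equation}
and such that $|\Delta|\le D$ on paths of unipotent matrices starting at the identity.

A {\em grading} of a symplectic vector bundle $\mathcal E$ is a compatible complex structure together with a unit section of $\det_\CC\mathcal E$. A symplectic trivialization determines a grading. A unitary frame is {\em special} if its determinant is the given section. The {\em phase} $\vartheta(e)\in\RR/\ZZ$ of a symplectic frame $e$ is the value of $\vartheta$ on its matrix in any special frame.

Let $\Psi_t:\mathcal E_{x_0}\to\mathcal E_{x_t}$ be a path of symplectic isomorphisms starting at the identity. Its {\em rotation number} $\rot(\Psi)$ is $\Delta$ of its matrix in any continuous family of special frames along $x_t$. This is invariant under homotopies with fixed endpoints. For a flow $\phi$, we write $\rot(\phi^t,x)$ for the rotation number of the linearized flow at $x$ up to time $t$. We need four rules.

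\begin{enumerate}
\item[(R1)] Under concatenation of two paths, $\rot$ is additive up to an error $D$. This is \eqref{eqn:qm}.

\item[(R2)] Let $e_t$ be any continuous family of symplectic frames along $x_t$, and let $A_t$ be the matrix of $\Psi_t$ in these frames. Then $\rot(\Psi)$ is within $2D$ of $\Delta(A)$ plus the net change of $\vartheta(e_t)$. Indeed, if $g_t$ is the matrix of $e_t$ in a special frame, then the matrix of $\Psi_t$ in the special frames is $g_tA_tg_0^{-1}$.

\item[(R3)] Two gradings differ by a class in $H^1(\,\cdot\,;\ZZ)$ of the base. If this class vanishes, then over any compact set the two rotation numbers differ by a bounded amount. Indeed, the second phase then lifts to a real function on the bundle of special frames of the first grading. This bundle has compact fibers, and we apply (R2).

\item[(R4)] Let $H=\mathcal H(I_1,\dots,I_l)$, where the functions $I_j$ Poisson commute. Up to an error $(l+1)D$, the number $\rot(\phi_H^t,x)$ is the sum of the rotation numbers of the flows of the $I_j$, run one after another for the times $t\,\partial_j\mathcal H(I(x))$. To see this, put $H_x=\sum\partial_j\mathcal H(I(x))I_j$. Then
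\[ d\phi_H^t(x)=d\phi^t_{H_x}(x)\,(1+tS),\qquad S=\sum X_{I_j}\otimes d(\partial_j\mathcal H\circ I),\]
and $S^2=0$.
\end{enumerate}

For a Reeb flow we take $\mathcal E=(\xi,d\alpha)$, which we identify with the quotient of $TY$ by the Reeb direction. When $\alpha$ is multiplied by a positive function, we keep the complex structure and rescale the section. By (R1) and compactness, $\alpha$ is strongly index-positive if and only if, for some $t_0$, all segments of length $t_0$ have rotation number greater than $D$. Hence the condition is $C^\infty$-open, with locally uniform constants.

\begin{example}\label{ex:ellipsoid}
The Reeb flow on $\partial E(a_1,\dots,a_n)$ is the restriction of a unitary flow on $\CC^n$ with rotation number $t\sum 1/a_i$. Along the boundary, $\CC^n$ is the sum of $\xi$ and a plane with an invariant frame, given by the radial and Reeb vector fields. By (R2) and (R3), the Reeb flow is strongly index-positive. If the ellipsoid is irrational, the flow is nondegenerate. It then has exactly one closed orbit of index $n-1+2k$ for each $k\ge1$, and no others \cite{gh}.
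\end{example}

\subsection{Long flow boxes}

We will twice use the following form of Rokhlin's lemma. Let $Q$ be a manifold of dimension $2d+1$, let $\Omega$ be a closed $2$-form of maximal rank, and let $R$ be a complete vector field spanning its kernel. Let $\beta$ be a $1$-form with $\beta(R)=1$ and $d\beta=\sigma\Omega$, where $\sigma\in\{0,1\}$. We measure volume with the invariant form $\beta\wedge\Omega^d/d!$. A {\em flow box of length $L$} is an embedding $\Theta:[0,L]\times B^{2d}(b)\to Q$ with
\[ \Theta^*\Omega=\omega_0,\qquad \Theta^*\beta=dt+\sigma\lambda_0 .\]
The coordinates on the ball give a symplectic frame of $TQ/\RR R$ over the box, which we call the {\em coordinate frame}.

\begin{lemma}\label{lem:boxes}
Suppose that $Q$ has finite volume and that the periodic points of $R$ have measure zero. For every $L\ge10$ there are finitely many disjoint flow boxes of length $L$ that fill more than $1/5$ of the volume. If $TQ/\RR R$ is graded, we can also arrange that the phase of the coordinate frame, lifted to $\RR$, varies by at most $1$ over each $\{0\}\times B^{2d}(b)$.
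\end{lemma}

\begin{proof}
Let $\phi$ be the flow and put $L'=L+2$. Choose countably many open transversals $S_1,S_2,\dots$, each with Darboux coordinates, such that $\phi$ embeds $[0,L']\times S_i$ and the sets $\phi^{(0,1)}S_i$ cover all nonperiodic points. Define Borel sets inductively by
\[ A_i=S_i\setminus\bigcup_{j<i}\phi^{[-L',L']}A_j .\]
The sets $\phi^{[0,L']}A_i$ are disjoint. The sets $\phi^{[-L',L']}A_j$ together cover every $S_i$, so the sets $\phi^{[-L',L'+1]}A_j$ cover almost all of $Q$. Hence the sets $\phi^{[0,L']}A_i$ fill at least a fraction $L'/(2L'+1)>1/4$ of the volume.

We keep this inequality while making three replacements. First replace the $A_i$ by compact subsets of finitely many of them. Then pass to open neighborhoods of these in the $S_i$, so small that their images under $\phi^{[0,L']}$ remain disjoint. Finally, by Vitali's theorem, pass to finitely many disjoint closed round balls in these neighborhoods.

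Apply Vitali's theorem again to subdivide these balls into much smaller ones, losing arbitrarily little volume. Over a small ball, in coordinates translated to its center, $\beta=dt+\sigma\lambda_0+dk$, where $k$ is a function on the ball that vanishes at the center. If the balls are small enough, then $|k|\le1$. The coordinate $t+k-1$ then gives a flow box of length $L$. These changes of coordinates do not affect the coordinate frame, so the condition on the phase holds for small balls by uniform continuity. Since $L/(4L')>1/5$, we are done.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:contact}}\label{sec:step}

It is enough to remove a fixed fraction of the volume, provided that this can be repeated.

\begin{proposition}\label{prop:step}
For each $m\ge5$ there is $\delta\in(0,1/2)$ with the following property. Let $\alpha$ be a nondegenerate, strongly index-positive contact form on a closed manifold of dimension $2m+1$, and let $T>0$. Then there is a nondegenerate, strongly index-positive form $\alpha'=f\alpha$ that agrees with $\alpha$ up to level $T$ and satisfies
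\[ 1/2\le f\le2,\qquad \vol(\alpha')\le(1-\delta)\vol(\alpha).\]
\end{proposition}

Theorem~\ref{thm:contact} follows by iteration. For Theorem~\ref{thm:main}, start with the boundary of an irrational ellipsoid of systole $1$, as in Example~\ref{ex:ellipsoid}, and take $T=n+1$. Any positive multiple $f\alpha$ of its contact form is the contact form of the star-shaped domain $X$ bounded by the points $\sqrt{f(z)}\,z$, and $\vol(f\alpha)=n!\vol(X)$. Agreement up to level $T$ implies that $X$ is dynamically convex with systole $1$.

We will deduce Proposition~\ref{prop:step} from the next statement, which says that the Calabi invariant can tend to $-\infty$ while all rotation numbers stay bounded below.

\begin{proposition}\label{prop:ham}
Let $m\ge5$. There are smooth compactly supported functions $G,K$ on $\RR^{2m}$, and a constant $C_0$, such that $\int K<\int G$ and
\[ \rot(\phi_K^t\phi_G^{-t},z)\ge-C_0\qquad\text{for all }t\ge0,\ z\in\RR^{2m}.\]
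Here the path follows the flow of $-G$ for time $t$, and then the flow of $K$ for time $t$.
\end{proposition}

As in \cite{abhs1,abhs2,saglam}, we lower the contact volume by inserting a Hamiltonian isotopy with negative Calabi invariant. The new point is that an orbit loses only a bounded amount of rotation in each box, however long and thin the box is.

\begin{proof}[Proof of Proposition~\ref{prop:step}, assuming Proposition~\ref{prop:ham}]
After a dilation, $G$ and $K$ are supported in the interior of $B^{2m}(1)$. Choose functions $\chi_-,\chi_+\ge0$ of integral $1$, supported in $(0,\frac12)$ and $(\frac12,1)$ respectively. On $[0,L]\times B^{2m}(b)$, set
\[ H_t(z)=\eta\left(\chi_+(t/L)\,K(z/\sqrt b)-\chi_-(t/L)\,G(z/\sqrt b)\right).\]
Let $Z$ be the radial vector field with $\iota_Z\omega_0=\lambda_0$. We fix $\eta>0$, independent of $L$ and $b$, so that $|H_t|+|dH_t(Z)|\le1/4$. The isotopy $\psi_t$, $0\le t\le L$, generated by $H$ is conjugate by a dilation to the path in Proposition~\ref{prop:ham} with time parameter $\eta L/b$, up to reparametrization. So its rotation number is at least $-C_0$ at every point.

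\smallskip
{\em Step 1: changing the form in a box.} Consider the map
\[ \Xi(t,z)=\big(t,\ z/\sqrt{1+H_t(z)}\big).\]
It is the identity near the boundary of the box. It is a diffeomorphism of the box because $1+H_t-dH_t(Z)>0$, which says that it has positive derivative along each ray. With $f=(1+H)\circ\Xi^{-1}$ we have
\[ \Xi^*\big(f\cdot(dt+\lambda_0)\big)=(1+H)\,dt+\lambda_0 .\]
The Reeb direction of the right hand side is spanned by $\partial_t+X_{H_t}$. On this vector the form takes the value $1+H_t-dH_t(Z)\in[\frac34,\frac54]$. So an orbit that enters the box at $(0,z)$ leaves at $(L,\psi_L(z))$, after a time between $3L/4$ and $5L/4$.

The new contact volume form is $(1+H_t-dH_t(Z))\,dt\wedge\omega_0^m$, and $\int dH_t(Z)\,\omega_0^m=-m\int H_t\,\omega_0^m$. Hence the volume of the box is multiplied by $1-10\delta$, where we define $\delta$ by
\[ 10\delta=\frac{(m+1)\,\eta}{\vol B^{2m}(1)}\int(G-K)\ \in\ (0,1/4].\]

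\smallskip
{\em Step 2: the rotation numbers.} Let $c,C$ be constants of strong index-positivity for $\alpha$. Call a nondegenerate closed orbit {\em low} if its period or its index is at most $T$. By \eqref{eqn:qm}, the low orbits of $\alpha$ have bounded period, so there are finitely many. Put $C_1=C_0+C+4D+1$. Choose $L\ge10$ larger than the periods of these orbits and such that
\begin{equation}\label{eqn:L}
cL/2\ge C_1+C+2D,\qquad 3L/4>T,\qquad cL-5D>T .
\end{equation}
Since $\alpha$ has only countably many closed orbits, Lemma~\ref{lem:boxes} applies with $\beta=\alpha$. Let $\alpha_1$ be the form obtained by performing Step 1 in each box. Then $\vol(\alpha_1)<(1-2\delta)\vol(\alpha)$. The low orbits of $\alpha$ are too short to meet the boxes.

Let $e$ be the coordinate frame of $\xi$ on a box. Let $e'$ be the frame for $\alpha_1$ given in the same way by the coordinates $\Xi$. In the frame $e$ the old linearized flow is the identity, and in the frame $e'$ the new one is $d\psi_t$. The two frames agree near the boundary of the box, which is connected. Their phases therefore have real lifts over the box that agree on the boundary; denote the common value by $\vartheta$.

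Applying (R2) to the old flow gives $\vartheta(L,z')-\vartheta(0,z')\ge cL-C-2D$ for all $z'$. Applying it to the new flow, we see that a crossing from $(0,z)$ to $(L,z')$ has rotation number at least
\[ -C_0+\vartheta(L,z')-\vartheta(0,z)-2D\ \ge\ cL-C_1 ,\]
where we used $|\vartheta(0,z')-\vartheta(0,z)|\le1$.

Now take an orbit segment of $\alpha_1$ made of $p$ complete crossings, each followed by a segment outside the boxes. Let $t$ be the total time spent outside. By (R1) and \eqref{eqn:L}, the rotation number is at least
\[ p\,(cL-C_1-C-2D)+ct\ \ge\ pcL/2+ct ,\]
which is at least $c/3$ times the length of the segment. An arbitrary segment differs from one of this kind by at most two partial crossings and one segment outside the boxes. Partial crossings have bounded length and rotation number, by compactness. So $\alpha_1$ is strongly index-positive. The same estimate shows that a closed orbit of $\alpha_1$ that meets a box has
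\begin{equation}\label{eqn:new}
\text{period}\ge3L/4,\qquad \rot\ge cL/2-2D ,
\end{equation}
where the term $2D$ allows for any choice of base point. All other closed orbits of $\alpha_1$ are nondegenerate orbits of $\alpha$.

\smallskip
{\em Step 3: restoring nondegeneracy.} We use the following standard fact \cite[Appendix]{abw}. Given an open set $O\subset Y$, for a $C^\infty$-generic positive function $g$ equal to $1$ outside $O$, all closed orbits of $g\alpha_1$ that meet $O$ are nondegenerate.

Take $Y\setminus O$ to be the closure of a small open neighborhood of the low orbits of $\alpha$, disjoint from the boxes, and choose such functions $g_i\to1$. A closed orbit of $g_i\alpha_1$ that misses $O$ is an orbit of $\alpha$, with the same linearization. So $g_i\alpha_1$ is nondegenerate. For large $i$ it is strongly index-positive with constants independent of $i$, and it satisfies the two inequalities in the proposition.

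Suppose that for infinitely many $i$ it has a low orbit $\gamma_i$ that is not a low orbit of $\alpha$. The periods of the $\gamma_i$ are bounded, so a subsequence converges to a closed orbit $\gamma$ of $\alpha_1$, and the periods and rotation numbers converge too. If $\gamma$ met a box, then \eqref{eqn:qm}, \eqref{eqn:L} and \eqref{eqn:new} would show that $\gamma_i$ is not low for large $i$. So $\gamma$ is a nondegenerate orbit of $\alpha$. It has the same index as $\gamma_i$ for large $i$, and hence it is low. But then $\gamma$ is an orbit of every $g_i\alpha_1$, and nondegeneracy forces $\gamma_i=\gamma$ for large $i$. This is a contradiction, so we can take $\alpha'=g_i\alpha_1$ with $i$ large.
\end{proof}

The next two subsections prove Proposition~\ref{prop:ham}.

\begin{remark}\label{rem:idea}
({\em Idea of the construction.}) Consider a flat symplectic bundle over a surface $\Sigma$ with boundary and of small area $P$. A Hamiltonian $K$ of size $P$, and so with integral of order $P^2$, can move a collar around $\partial\Sigma$ at unit speed. Its rotation rate is the Euler characteristic of $\Sigma$ plus the rotation of the boundary holonomy. We take a torus with one hole as the base and a product of three tori as the fiber, and the rate is at least
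\[ -1+3\cdot\tfrac12>0 .\]
A disc as base would also give a positive rate, but then the holonomy would be trivial. Here it is aperiodic, so a fixed fraction of the collar is filled by flow boxes that wind $L$ times around $\partial\Sigma$. When $P$ is small, these contain ellipsoids of width comparable to $LP$. Turning the ellipsoids backwards uses up the rotation supplied by $K$, and is done by a Hamiltonian $-G$ with $\int G$ of order $LP^2$.

That flat plane bundles can have nonzero Euler class goes back to Milnor \cite{milnor}. Wu \cite{wu} has used flat torus bundles in which this class outweighs the Euler characteristic of the base to construct closed aspherical symplectic manifolds with $c_1\cdot[\omega]^{n-1}>0$. Our bundle is a relative, exact counterpart of those examples.
\end{remark}

\begin{remark}\label{rem:plane}
Proposition~\ref{prop:ham} is false for $m=1$. In the plane, the Calabi invariant is proportional to the average winding number of pairs of points \cite{gg}. The winding number of a pair equals that of some tangent vector along the segment joining them \cite{florio}. So a lower bound on all rotation numbers gives a lower bound on the Calabi invariant.
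\end{remark}

\subsection{A flat bundle}\label{sec:bundle}

Let
\[ \mA=\begin{pmatrix}1&1\\1&2\end{pmatrix},\quad \mB=\begin{pmatrix}1&-1\\-1&2\end{pmatrix},\quad \mC=\mA\mB\mA^{-1}\mB^{-1}=-\begin{pmatrix}1&0\\6&1\end{pmatrix}.\]
Choose lifts $\tilde\mA,\tilde\mB$ to the universal cover $\SLt$ of $\Sp(2)$, and let $\tilde\mC$ be their commutator. Since $-\mC$ is unipotent, $\tilde\mC$ is the product of a unipotent path and an odd number of half turns. Exchanging $\mA$ and $\mB$ inverts $\tilde\mC$, so after doing this if necessary we may assume that the number is positive. Then
\begin{equation}\label{eqn:half}
\mC(x,y)=(-x,\pm6x-y),\qquad \Delta(\tilde\mC^j)\ge j/2-D\quad\text{for }j\ge0 .
\end{equation}
These matrices act on $\TT^2=\RR^2/\ZZ^2$, where we write $|x|$ for the distance from $x$ to $\ZZ$. A closed symplectic torus does not fit in $\RR^{2m}$, so we modify the action near the origin and make a puncture there.

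By cutting off quadratic Hamiltonians radially, choose two compactly supported Hamiltonian isotopies of $\RR^2$ that commute with $-1$ and that, near $0$, are linear paths representing $\tilde\mA^{-1}$ and $\tilde\mB^{-1}$. Let $0<\eps<1/20$. Conjugate the isotopies by a dilation whose factor is a small fixed multiple of $\eps$, and compose their time-one maps with $\mA$ and $\mB$. We obtain symplectomorphisms $\mA_\eps,\mB_\eps$ of $\TT^2$ with the following properties.
\begin{itemize}
\item They commute with $-1$ and are the identity near $0$.
\item Their derivatives come with continuous lifts $\TT^2\to\SLt$, whose values lie in a compact set independent of $\eps$. By the chain rule, the derivative of any word in $\mA_\eps,\mB_\eps$ then has a lift.
\item At distance at least $\eps$ from $0$, the commutator $\mC_\eps=\mA_\eps\mB_\eps\mA_\eps^{-1}\mB_\eps^{-1}$ equals $\mC$, and its lifted derivative equals $\tilde\mC$.
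\end{itemize}
By the second property and \eqref{eqn:qm}, there is a constant $h_0>0$, {\em independent of $\eps$}, such that $\Delta(d\mC_\eps^j(z))\ge j(\frac12-h_0)$ for all $z$ and all $j\ge0$. By the third, $\mC_\eps$ preserves $\{|x|\ge\eps\}$ and its complement.

Let $h:\TT^2\to[0,h_0]$ be a smooth even function of $x$ that equals $h_0$ for $|x|\le\eps$ and $0$ for $|x|\ge2\eps$. Using \eqref{eqn:half} on $\{|x|\ge\eps\}$, we get
\begin{equation}\label{eqn:h}
h\circ\mC_\eps=h,\qquad \int_{\TT^2}h\le4h_0\eps,\qquad \Delta(d\mC_\eps^j(z))\ge j\left(\tfrac12-h(z)\right)-D
\end{equation}
for all $z\in\TT^2$ and $j\ge0$.

Choose $\rho_0>0$ so that the round disc of area $5\rho_0$ about $0$ lies in $\{|x|<\eps\}$ and is fixed pointwise by $\mA_\eps$ and $\mB_\eps$. Let $\rho$ be a smooth function on $\TT^2$ that is radial and nondecreasing on this disc, is constant outside it, and equals $\pi(x^2+y^2)$ on the disc of area $4\rho_0$. The punctured torus $F=\{\rho>\rho_0\}$ and the function $\rho$ are invariant under $\mA_\eps$ and $\mB_\eps$.

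Let $\Sigma$ be the interior of a Liouville domain of area $1$ whose underlying surface has genus one and one boundary component. The complement of its core is a collar $(0,1)\times\RR/\ZZ$, with coordinates $(u,\theta)$ and area form $du\wedge d\theta$. The core has area zero, and we extend $u$ continuously by $0$ over it.

The boundary loop is the commutator of a free basis of $\pi_1(\Sigma)$. So there is a flat $F$-bundle $W_1\to\Sigma$, with holonomy generated by $\mA_\eps$ and $\mB_\eps$, whose parallel transport once around the collar in the direction $\partial_\theta$ is $\mC_\eps$. Let $W\to\Sigma$ be the fiber product of three copies of $W_1$. It is an open $8$-manifold with a symplectic form $\omega$, which in flat charts is the product form on $\Sigma\times F^3$.

Write $z_i=(x_i,y_i)$ for the points of the three factors. The functions $\rho_i=\rho(z_i)$ are defined on all of $W$. By \eqref{eqn:h}, the functions $h_i=h(z_i)$ are defined over the collar.

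We trivialize $TW$ as follows. The lifted derivatives define an action of the free group $\pi_1(\Sigma)$ on $F\times\SLt$. This gives a principal $\SLt$-bundle over $W_1$ that covers the frame bundle of the vertical tangent bundle. Since $\SLt$ is contractible, it has a section, and the section trivializes the vertical tangent bundle. We use this trivialization in each of the three factors, and any symplectic trivialization of $T\Sigma$.

\begin{lemma}\label{lem:three}
In this trivialization the following hold, with errors that are uniform in $t$ and in starting points in a compact subset of the domain of the function concerned.
\begin{enumerate}
\item For $t\ge0$, the flow of $-u$ has rotation number at least $t(\frac12-h_1-h_2-h_3)-O(1)$.
\item The flow of $h_i$ has rotation number $O(1)$.
\item Where $\rho_i<4\rho_0$, the flow of $\rho_i$ has rotation number $-t+O(1)$.
\end{enumerate}
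\end{lemma}

\begin{proof}
All these flows preserve $u$ and the $\rho_i$, so the orbits in question stay in a compact set. In a flat chart, our vertical frame differs from the constant frame of $\TT^2$ by the section, viewed as a continuous map to $\SLt$. By \eqref{eqn:qm}, we may therefore compute with lifted derivatives in the constant frame, at the cost of a bounded error. The flow of $h_i$ is a shear and the flow of $\rho_i$ is a rigid negative rotation, which gives (2) and (3).

The flow of $-u$ is parallel transport along $\partial_\theta$. By \eqref{eqn:h}, the $i$th fiber factor contributes at least $t(\frac12-h_i)-O(1)$. On $T\Sigma$ the flow preserves the frame $(\partial_u,\partial_\theta)$. By the Poincar\'e-Hopf theorem, the phase of this frame changes by the Euler characteristic $-1$ in each turn. Adding the contributions gives (1).
\end{proof}

Put $r=m-4\ge1$. Let $W_0=\{u<1/2,\ \rho_i>3\rho_0/2\text{ for all }i\}$, a relatively compact open subset of $W$.

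\begin{lemma}\label{lem:embed}
For some $a_0>0$ there is a symplectic embedding $W_0\times B^{2r}(a_0)\to\RR^{2m}$ such that the standard grading of $\RR^{2m}$ and the product grading differ by the zero class.
\end{lemma}

\begin{proof}
We first check that $\omega$ is exact. Since $\Sigma$ and $F$ have the homotopy type of graphs, $H^2(W_1;\RR)=H^1(\Sigma;H^1(F;\RR))$, with local coefficients. The fiberwise involution $z\mapsto-z$ acts on this group by $-1$, and it preserves the closed form $dx\wedge dy$. So this form is exact on $W_1$, and hence $\omega$ is exact.

We use Gromov's h-principle \cite{gromov}, \cite[Thm.~12.1.1]{em} in the following form. Let $(W,\omega)$ be an open exact symplectic manifold of dimension at most $2N-2$. Suppose that it has a smooth embedding in $\RR^{2N}$ whose differential is homotopic, through fiberwise injective bundle maps, to one that pulls $\omega_0$ back to $\omega$. Then there is an embedding $\iota:W\to\RR^{2N}$ with $\iota^*\omega_0=\omega$.

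We verify the hypothesis for $N=5$. By Hirsch's theorem \cite{hirsch}, there is an immersion $W\to\RR^{10}$ whose differential is homotopic to our trivialization $TW\to\RR^8\subset\RR^{10}$. The surface $\Sigma$ is a disc with two bands, and $F^3$ has a handle decomposition with indices at most $3$. So $W$ has a finite handle decomposition with indices at most $4$, and it can be isotoped into any neighborhood of a compact $4$-dimensional complex. Since $4+4<10$, a generic perturbation of the immersion is injective on this complex, and thus embeds a neighborhood of it. Composing with the isotopy gives the required smooth embedding.

The symplectic normal bundle of $\iota$ is a complex line bundle with first Chern class $-c_1(TW)=0$, so it is trivial. Changing its trivialization by a map $W\to U(1)$ changes the difference of the two gradings by an arbitrary class in $H^1(W;\ZZ)$. We can therefore make this difference zero. Now apply the symplectic neighborhood theorem over $W_0$, and take the product with $\CC^{m-5}$.
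\end{proof}

\subsection{Proof of Proposition~\ref{prop:ham}}

We construct $G$ and $K$ with compact support in the interior of $W_0\times B^{2r}(a_0)$, and extend them by zero. By Lemma~\ref{lem:embed} and (R3), we may compute rotation numbers in the product trivialization. Let $s=\pi|w|^2$, where $w$ is the coordinate on $B^{2r}(a_0)$.

There are three parameters. The numbers $\eps$ and $L\ge10$ are chosen first, subject only to \eqref{eqn:choice} below. Then $a>0$ is chosen sufficiently small, and we put $P=a/L$. Terms written $O(1)$ may depend on these parameters, but not on the time or the starting point.

\smallskip
{\em Step 1: the function $K$.} Choose smooth functions on $\RR$ as follows.
\begin{itemize}
\item $f_1$ is nonincreasing with values in $[0,2P]$. It is constant on $(-\infty,P/2]$, has slope $-1$ on $[P,2P]$, and vanishes on $[3P,\infty)$.
\item $f_2$ is nonincreasing, equals $1$ on $(-\infty,a/2]$, and vanishes on $[a,\infty)$.
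\item $f_3$ is nondecreasing, vanishes on $(-\infty,2\rho_0]$, and equals $1$ on $[3\rho_0,\infty)$.
\end{itemize}
With $\bar h=h_1+h_2+h_3$, define
\[ K=f_1\big(u-(a-s)\bar h\big)\,f_2(s)\prod_{i=1}^3f_3(\rho_i-s).\]
Where $u<P/2$, the first factor can be replaced by the constant $f_1(0)$ without changing $K$. So $K$ extends smoothly over the core of $\Sigma$, although $\bar h$ is not defined there. If $a<\min(a_0,\rho_0)$ and $3P+3h_0a<1/2$, then $K$ has compact support in the interior of $W_0\times B^{2r}(a_0)$.

On the support of $K$ we have $u\le3P+a\bar h$ and $s\le a$. The core has area zero, and $\bar h$ has integral at most $12h_0\eps$ over each fiber. Hence
\begin{equation}\label{eqn:intK}
\int K\ \le\ 2P\,(3P+12h_0\eps a)\,a^r\ =\ \frac{a^{r+2}}{L}\left(\frac6L+24h_0\eps\right).
\end{equation}

The functions $u,h_i,\rho_i,s$ Poisson commute, since $h$ is constant on the support of $d\rho$. We regard $K$ as a function of these variables, and set $\tau=-\partial_uK\ge0$. Differentiating the formula for $K$ gives $\partial_{\rho_i}K\ge0$ and
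\begin{equation}\label{eqn:ds}
-\partial_sK\ \ge\ \tau\bar h+\sum_i\partial_{\rho_i}K\ \ge\ 0 .
\end{equation}
This inequality is the reason for the way $s$ enters $K$: rotation in the normal direction makes up for the rotation lost at the punctures.

The derivatives in $u$ and $h_i$ vanish for $u<P/2$, and the derivative in $\rho_i$ vanishes for $\rho_i\ge4\rho_0$. So Lemma~\ref{lem:three} applies with uniform errors. The flow of $-s$ has rotation number $rt$. Since $r\ge1$, we obtain from (R4) and \eqref{eqn:ds} that for $t\ge 0$
\begin{align*}
\rot(\phi_K^t,\cdot)&\ge t\Big(\tau\big(\tfrac12-\bar h\big)-\sum_i\partial_{\rho_i}K-r\,\partial_sK\Big)-O(1)\\
&\ge \tau t/2-O(1).
\end{align*}
On the open set
\[ U=\{P<u<2P,\ \ s<a/2,\ \ |x_i|>2\eps\text{ for all }i\}\]
we have $K=f_1(u)$ and $\tau=1$. Therefore
\begin{equation}\label{eqn:rotK}
\rot(\phi_K^t,\cdot)\ge-O(1)\ \text{ everywhere},\qquad \rot(\phi_K^t,\cdot)\ge t/2-O(1)\ \text{ on }U .
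\end{equation}

\smallskip
{\em Step 2: the function $G$.} Let $Q$ be the mapping torus of $\mC\times\mC\times\mC$ acting on $\{|x_i|>2\eps\text{ for all }i\}\subset(\TT^2)^3$. Equip it with $\Omega=\sum dx_i\wedge dy_i$, $\beta=d\theta$ and the suspension flow. Then
\[ U=(P,2P)\times Q\times\{s<a/2\},\qquad \omega=du\wedge\beta+\Omega+\omega_0 .\]
The volume of $Q$ is $(1-4\eps)^3>1/2$. By \eqref{eqn:half}, the coordinates $x_i$ of a periodic point are rational, so periodic points have measure zero. Lemma~\ref{lem:boxes}, with $\sigma=0$, gives finitely many disjoint flow boxes $[0,L]\times B^6(b_j)$ in $Q$ with
\begin{equation}\label{eqn:fill}
\sum_jL\,b_j^3/6>1/10 .
\end{equation}
These boxes do not depend on $a$, so we may assume that $a\le b_j$ for all $j$.

Each box gives a copy of $(P,2P)\times(0,L)\times B^6(b_j)\times\{s<a/2\}$ in $U$, with the product symplectic form. The rectangle has area $PL=a$, so it contains a symplectically embedded disc of area $a/2$. Thus $U$ contains disjoint symplectic copies of the open ellipsoids $\{q_j<1\}$, where
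\[ q_j(v,z)=\frac{2\pi|v|^2}{a}+\frac{\pi|z|^2}{b_j},\qquad v\in\CC^{r+1},\ z\in\CC^3 .\]

Fix, independently of all parameters, a nonzero smooth function $f_4\ge0$ on $[0,\infty)$ that has compact support in $[0,1)$ and satisfies $|f_4'|\le1$. Set
\[ G=\frac{a}{4m}\,f_4(q_j)\]
on the $j$th ellipsoid, and $G=0$ elsewhere. By scaling, the integral of $G$ over this ellipsoid is $a^{r+2}b_j^3$ times a positive constant depending only on $m$. So \eqref{eqn:fill} gives
\begin{equation}\label{eqn:intG}
\int G\ \ge\ \kappa_m\,\frac{a^{r+2}}{L},
\end{equation}
where $\kappa_m>0$ depends only on $m$.

In the coordinates $(v,z)$, the flow of $-q_j$ is unitary, with rotation rate $2(r+1)/a+3/b_j\le2m/a$. There are finitely many ellipsoids and they are simply connected, so (R3) and (R4) give
\begin{equation}\label{eqn:rotG}
\rot(\phi_G^{-t},\cdot)\ge-t/2-O(1)\ \text{ on }U .
\end{equation}
The flow of $G$ preserves $U$, and it is the identity near every point outside $U$.

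\smallskip
{\em Step 3: conclusion.} Since $h_0$ and $\kappa_m$ do not depend on the parameters, we can choose $\eps$ and $L$ at the outset so that
\begin{equation}\label{eqn:choice}
6/L+24h_0\eps<\kappa_m .
\end{equation}
Then $\int K<\int G$ by \eqref{eqn:intK} and \eqref{eqn:intG}.

A point of $U$ stays in $U$ under $\phi_G^{-t}$. By \eqref{eqn:rotG}, \eqref{eqn:rotK} and (R1), its rotation number along the whole path is at least $-t/2+t/2-O(1)$. A point outside $U$ has rotation number zero along the first half of the path, and at least $-O(1)$ along the second. This proves Proposition~\ref{prop:ham}, and with it Theorems~\ref{thm:main} and \ref{thm:contact}. \qed

\subsection{Proof of Corollary~\ref{cor:cap} and Theorem~\ref{thm:flat}}

We use the following properties of the capacities $c_k$ of star-shaped domains \cite[Thm.~1.1]{gh}. They are monotone under symplectic embeddings and satisfy $c_k(T\cdot X)=Tc_k(X)$. If the Reeb flow on $\partial X$ is nondegenerate, then $c_k(X)$ is the period of a closed orbit of index $n-1+2k$. A compact subset of an open cylinder lies in an ellipsoid of the same width, so $c_1$ is at most the cylindrical capacity $c_Z$.

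\begin{proof}[Proof of Corollary~\ref{cor:cap}]
Apply Theorem~\ref{thm:contact} to $\partial E$ with $T=n-1+2N$, where $N\ge 1$. The resulting domain $X$ is dynamically convex, and its volume is as small as we like. For $k\le N$, its only closed orbit of index $n-1+2k$ is that of $E$, so $c_k(X)=c_k(E)$. In particular $c_Z(X)\ge c_1(E)$, while the Gromov width of $X$ is at most $(n!\vol X)^{1/n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Fix an irrational ellipsoid $X_0=E(1,a_2,\dots,a_n)$ with all $a_i>1$. For $j<0$, let $X_j=E(1,a_2,\dots,2^{-j}a_n)$. For $j>0$, let $X_j$ be obtained from $X_{j-1}$ by Proposition~\ref{prop:step} with $T=n+1$. All these domains are dynamically convex, and for every $j\in\ZZ$
\[ c_1(X_j)=1,\qquad \vol(X_{j+1})\le(1-\delta)\vol(X_j),\qquad \tfrac12\cdot X_j\subset X_{j+1}\subset2\cdot X_j .\]

The function $\ln c_1$ is $1$-Lipschitz for $d_{SM}$. The function $\ln c_1-\frac1n\ln\vol$ is $2$-Lipschitz and invariant under scaling. Together with the inclusions above, this gives
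\[ \max\Big(|x-x'|,\ \frac{\delta}{2n}|j-j'|\Big)\ \le\ d_{SM}\big(e^x\cdot X_j,\ e^{x'}\cdot X_{j'}\big)\ \le\ |x-x'|+|j-j'|\ln2 .\]
So $\Phi(x,y)=e^x\cdot X_{\lfloor y\rfloor}$ is a quasi-isometric embedding, and its values for $y\le0$ are ellipsoids.

Finally, $\ln c_Z-\frac1n\ln\vol$ is also $2$-Lipschitz. It is bounded above on convex domains by \eqref{eqn:viterbo}. It is bounded above on monotone toric domains because $c_Z$ equals the Gromov width there \cite{cgh2}. On $\Phi(x,y)$ with $y\ge0$ it is at least $\frac{\delta}{n}\lfloor y\rfloor-\frac1n\ln\vol(X_0)$. This gives the stated lower bound on the distance.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abhs1} A. Abbondandolo, B. Bramham, U. Hryniewicz and P. Salom\~ao, {\em Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. 211 (2018), 687--778.

\bibitem{abhs2} A. Abbondandolo, B. Bramham, U. Hryniewicz and P. Salom\~ao, {\em Systolic ratio, index of closed orbits and convexity for tight contact forms on the three-sphere}, Compos. Math. 154 (2018), 2643--2680.

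\bibitem{abw} P. Albers, B. Bramham and C. Wendl, {\em On nonseparating contact hypersurfaces in symplectic $4$-manifolds}, Algebr. Geom. Topol. 10 (2010), 697--737.

\bibitem{amo} S. Artstein-Avidan, V. Milman and Y. Ostrover, {\em The $M$-ellipsoid, symplectic capacities and volume}, Comment. Math. Helv. 83 (2008), 359--369.

\bibitem{bg} J. Barge and \'E. Ghys, {\em Cocycles d'Euler et de Maslov}, Math. Ann. 294 (1992), 235--265.

\bibitem{ched} J. Chaidez and O. Edtmair, {\em 3D convex contact forms and the Ruelle invariant}, Invent. Math. 229 (2022), 243--301.

\bibitem{ched2} J. Chaidez and O. Edtmair, {\em The Ruelle invariant and convexity in higher dimensions}, arXiv:2205.00935.

\bibitem{cgh} D. Cristofaro-Gardiner and R. Hind, {\em On the large-scale geometry of domains in an exact symplectic 4-manifold}, arXiv:2311.06421.

\bibitem{cgh2} D. Cristofaro-Gardiner and R. Hind, {\em On the agreement of symplectic capacities in high dimension}, arXiv:2307.12125.

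\bibitem{dgrz} J. Dardennes, J. Gutt, V. Ramos and J. Zhang, {\em Coarse distance from dynamically convex to convex}, arXiv:2308.06604.

\bibitem{em} Y. Eliashberg and N. Mishachev, {\em Introduction to the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{florio} A. Florio, {\em Torsion and linking number for a surface diffeomorphism}, Math. Z. 292 (2019), 231--265.

\bibitem{gg} J.-M. Gambaudo and \'E. Ghys, {\em Enlacements asymptotiques}, Topology 36 (1997), 1355--1379.

\bibitem{gromov} M. Gromov, {\em Partial differential relations}, Springer, 1986.

\bibitem{gh} J. Gutt and M. Hutchings, {\em Symplectic capacities from positive $S^1$-equivariant symplectic homology}, Algebr. Geom. Topol. 18 (2018), 3537--3600.

\bibitem{ghr} J. Gutt, M. Hutchings and V. Ramos, {\em Examples around the strong Viterbo conjecture}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{hko} P. Haim-Kislev and Y. Ostrover, {\em A counterexample to Viterbo's conjecture}, arXiv:2405.16513.

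\bibitem{hirsch} M. Hirsch, {\em Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959), 242--276.

\bibitem{hwz} H. Hofer, K. Wysocki and E. Zehnder, {\em The dynamics on three-dimensional strictly convex energy surfaces}, Ann. of Math. 148 (1998), 197--289.

\bibitem{mrv} A. Melo, V. Ramos and A. Vicente, {\em Symplectic capacities of $S^1$-invariant dynamically convex domains in $\RR^4$}, arXiv:2606.02452.

\bibitem{milnor} J. Milnor, {\em On the existence of a connection with curvature zero}, Comment. Math. Helv. 32 (1958), 215--223.

\bibitem{saglam} M. Sa\u glam, {\em Contact forms with large systolic ratio in arbitrary dimensions}, arXiv:1806.01967.

\bibitem{sz} D. Salamon and E. Zehnder, {\em Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. 45 (1992), 1303--1360.

\bibitem{vit} C. Viterbo, {\em Metric and isoperimetric problems in symplectic geometry}, J. Amer. Math. Soc. 13 (2000), 411--431.

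\bibitem{wu} J. Wu, {\em Aspherical symplectic manifolds with positive first Chern degree}, arXiv:2610.34998.

\end{thebibliography}
\end{document}
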